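\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\mathsf b}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\dlog}{d\log}

\begin{document}
\title{Constant scalar curvature K\"ahler resolutions of orbifolds and klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Kcsc orbifold has a resolution carrying Kcsc metrics in classes arbitrarily close to the original one. Nothing is assumed on the dimension, the local models or the position of the singular strata. The same holds for extremal metrics, and for projective klt varieties with coercive Mabuchi energy. The geometric input is that all these spaces are resolved by a finite tower of morphisms of Fano type.
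\end{abstract}
\maketitle

\section{Introduction}

We ask whether a compact K\"ahler orbifold of constant scalar curvature (Kcsc) has a resolution which is again Kcsc, in classes close to the given one. Arezzo and Pacard \cite{AP1} obtained this by gluing, for isolated singularities with scalar flat ALE resolutions and in the absence of holomorphic vector fields. The main theorem of Arezzo, Lena and Mazzieri \cite{ALM1} allows vector fields, under three hypotheses:
\begin{itemize}
\item the singular points $p_j$ are isolated;
\item each local model $\CC^m/\Gamma_j$ has a Ricci flat ALE resolution;
\item the potentials $\varphi_i$ of the vector fields satisfy the \emph{balancing condition} $\sum_jb_j(\Delta\varphi_i+s_\omega\varphi_i)(p_j)=0$ for some $b_j>0$, together with a rank condition.
\end{itemize}
Extremal metrics and scalar flat models were treated in \cite{ALM2}, and certain non-isolated singularities in \cite{Naj}. Arezzo, Della Vedova and Mazzieri \cite{ADM} showed that balancing is essentially necessary on a given ALE resolution.

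The most general result known to us is due to Boucksom, Jonsson and Trusiani \cite{BJT}. They prove that coercivity of the Mabuchi energy passes from a klt space to any resolution \emph{of Fano type}, and they point out that it is unknown whether such a resolution exists. The same hypothesis enters the construction of singular Kcsc metrics in \cite{PT}. It was recently removed from that construction by Y.~Liu \cite{Liu}, whose theorem concerns singular metrics on the variety itself. For smooth metrics on a resolution, we show that none of these hypotheses is needed once the resolution may be chosen.

\begin{teo}\label{main}
Let $(M,\omega)$ be a compact K\"ahler orbifold of dimension $m\ge2$, with singular set of codimension at least $2$.
\begin{enumerate}
\item If $\omega$ is extremal, there are a resolution $\pi:\tilde M\to M$, biholomorphic over the smooth locus, and an open set $\mathcal U$ of K\"ahler classes on $\tilde M$ with $\pi^*[\omega]\in\overline{\mathcal U}$, such that every class in $\mathcal U$ contains an extremal metric.
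\item If $\omega$ is Kcsc, there is a resolution $\pi:\tilde M\to M$, biholomorphic over the smooth locus minus finitely many points, which has Kcsc metrics in a sequence of classes converging to $\pi^*[\omega]$.
\end{enumerate}
\end{teo}

Quotient singularities are not the limit of the method.

\begin{teo}\label{mainklt}
Let $X$ be a projective klt variety of dimension $m\ge 2$, let $T$ be a maximal compact torus of its reduced automorphism group, and let $\omega$ be a K\"ahler form whose relative Mabuchi energy is coercive modulo $T_\CC$.
\begin{enumerate}
\item There is a projective resolution $\pi:\tilde X\to X$ on which the classes of extremal metrics contain an open set with $\pi^*[\omega]$ in its closure.
\item If the Futaki invariant of $[\omega]$ vanishes, there is a projective resolution with Kcsc metrics in a sequence of classes converging to $\pi^*[\omega]$.
\end{enumerate}
\end{teo}

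Both results rest on the following substitute for a resolution of Fano type.

\begin{teo}\label{tower}
Let $X$ be a compact K\"ahler orbifold or a projective klt variety, with the action of a torus $T$ of reduced automorphisms. There is a sequence $X_r\to\dots\to X_0=X$ of $T$-equivariant morphisms of Fano type between klt spaces, with $X_r$ smooth. For an orbifold, the composition is biholomorphic over the smooth locus.
\end{teo}

Some comments are in order. The intermediate spaces $X_i$ are singular, so we need the theorem of \cite{BJT} for a morphism with singular source. We give a different proof of it, which covers this case (Theorem \ref{lift}). For klt varieties the tower is built with foliations, and depends on the recent preprints \cite{CHL1,CHL2,CLSS}. Theorem \ref{main} does not use them.

One might hope for extremal metrics in \emph{all} K\"ahler classes near $\pi^*[\omega]$, on every resolution. Example \ref{counter} shows that this is false, even over a smooth surface. We do not decide whether every equivariant resolution has \emph{some} extremal classes near $\pi^*[\omega]$, except for surfaces. We also make no claim on the convergence of the metrics, and the resolutions of Theorem \ref{mainklt} may modify the smooth locus.

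\section{Notations and preliminaries}

\subsection{Morphisms of Fano type}
A \emph{klt space} is a normal compact K\"ahler space of dimension $m\geq2$ with Kawamata log terminal singularities. We fix a compact torus $T$ of reduced automorphisms, that is, automorphisms acting trivially on the Albanese torus of a resolution. Its Lie algebra is $\mathfrak t$. All modifications are $T$-equivariant and all K\"ahler forms are $T$-invariant.

\begin{definition}
A projective bimeromorphic morphism $\pi:Y\to X$ of klt spaces is \emph{of Fano type} if there is a $\QQ$-divisor $B\ge0$ such that $(Y,B)$ is klt and $-(K_Y+B)$ is either $\pi$-ample or pulled back from $X$.
\end{definition}

\subsection{The Mabuchi energy}
Let $Z$ be a compact K\"ahler $T$-manifold with an invariant volume form $dV$. Let $\omega$ be an invariant closed semipositive form with $V=\int\omega^m>0$. In practice $Z$ resolves a klt space $X$, and $\omega$ is the pull-back of a K\"ahler form. Let $\Phi:Z\to\mathfrak t^*$ be the moment map with zero mean, and let $\cP(\omega)$ be the set of bounded invariant $\omega$-psh functions. Write $\omega_u=\omega+dd^cu$, with moment map $\Phi_u$. For a closed $(1,1)$-current $\theta$ which is a difference of positive ones, and an affine function $\ell$ on $\mathfrak t^*$, put
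\[
E_\theta(u)=\sum_{j=0}^{m-1}\int u\,\theta\wedge\omega_u^j\wedge\omega^{m-1-j},\qquad
E_\ell(u)=\int_0^1dt\int u\,\ell(\Phi_{tu})\,\omega_{tu}^m .
\]
The second functional extends to bounded $u$ by regularization \cite[\S3]{BJT}. Since $\Phi_u$ takes values in a fixed polytope,
\begin{equation}\label{lip}
|E_\ell(u)-E_\ell(v)|\le C\sum_{j=0}^m\int|u-v|\,\omega_u^j\wedge\omega_v^{m-j}.
\end{equation}
We write $E$ for $E_\ell$ with $\ell=1$, and set
\[
J(u)=V\sup u-E(u),\qquad I(u,v)=\int(u-v)(\omega_v^m-\omega_u^m).
\]
Regarding $\xi\in\mathfrak t$ as a linear function on $\mathfrak t^*$, we define $\bb(u)\in\mathfrak t^*$ by $\langle\bb(u),\xi\rangle=E_\xi(u)$.

A finite measure $\nu=e^{-f}dV$ is \emph{admissible} if $f$ is a smooth function plus a real combination of functions $\log|s|^2$, where $s$ is a section of a Hermitian line bundle. Put $\Ric\nu=\Ric dV+dd^cf$ and $H_\nu(\mu)=\int\log(\mu/\nu)\,d\mu$. The relative Mabuchi energy is
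\begin{equation}\label{mab}
\cM_\omega(u)=H_\nu(\omega_u^m)-E_{\Ric\nu}(u)+E_\ell(u).
\end{equation}
By integration by parts, changing $\nu$ only adds a constant. Here $\ell$ is the unique affine function making $\cM_\omega$ invariant under constants and under the natural action $u\mapsto u^g$ of $T_\CC$ \cite[\S3]{BJT}. It is constant exactly when the Futaki invariant $\Fut_\omega\in\mathfrak t^*$ vanishes. The latter is the equivariant intersection number $c_1^T(Z)\cdot(\omega+\Phi)^m$. Both $\ell$ and $\Fut_\omega$ are computed from integrals of smooth forms on $Z$, so they are locally Lipschitz in $\omega$ for the $C^0$ norm.

Divisors exceptional over $X$ do not contribute to $E_{\Ric\nu}$, so \eqref{mab} does not depend on $Z$. We call $\omega$ \emph{coercive} if $\cM_\omega(u)\ge\delta\inf_{g\in T_\CC}J(u^g)-C$ on $\cP(\omega)$ for some $\delta>0$. This depends only on $[\omega]$.

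\begin{teo}[Chen--Cheng \cite{CC}, He \cite{He}; see also \cite{BJT}]\label{cc}
If $X$ is smooth, $T$ is maximal and $\omega$ is a coercive K\"ahler form, then $[\omega]$ contains an extremal metric. This metric is Kcsc if $\Fut_\omega=0$.
\end{teo}

\subsection{Pluripotential estimates}
Fix a K\"ahler form $\kappa$ on $Z$. The constants below are uniform when $\omega\le C\kappa$ and $V\geq C^{-1}$.

\smallskip\noindent
(P1) \cite{BEGZ} A non-pluripolar measure of mass $V$ equals $\omega_u^m$ for a unique $u$ of full mass with $\sup u=0$. If its density is bounded in $L^2(dV)$, then $u$ is uniformly bounded. If $u,v$ have full mass and $\omega_u^m\le c\,\omega_v^m$ on $\{u<v\}$ with $c<1$, then $u\ge v$ (the \emph{domination principle}).

\smallskip\noindent
(P2) If $v$ is $C\kappa$-psh with $\sup v=0$ and $\nu$ is admissible, then $\int e^{-\alpha v}d\nu\le C$ for a uniform $\alpha>0$. By Jensen's inequality, $\int|v|\,d\mu\le C(H_\nu(\mu)+C)$ for $\mu$ of mass $V$. Hence the quantities $H_\nu+C$ are comparable for different $\nu$, and $J(u)\le C(H_\nu(\omega_u^m)+C)$.

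\smallskip\noindent
(P3) If $u,v,u_1,\dots,u_m\in\cP(\omega)$ have $\sup=0$ and $J\le R$, then
\[
\int|u-v|\,\omega_{u_1}\wedge\dots\wedge\omega_{u_m}\le C+C\,I(u,v)^{\gamma}R^{1-\gamma},\qquad\gamma=2^{-m}.
\]
Indeed, for potentials in this range one has $|\int(u-v)(\omega_a^m-\omega^m)|\le CI(u,v)^\gamma R^{1-\gamma}$ \cite[\S1.2]{BJT}. Apply this to the pairs $(u,\max\{u,v\})$ and $(v,\max\{u,v\})$, whose values of $I$ add up to $I(u,v)$, with $a$ the mean of the $u_i$. Then use $\int|u-v|\,\omega^m\le C$.

\begin{lemma}\label{slice}
Let $\nu$ be admissible. A K\"ahler form $\omega$ on a klt space is coercive if and only if, for some $\delta\in(0,1]$,
\[
\cM_\omega(u)\ge\delta H_\nu(\omega_u^m)-C|\bb(u)|-C\qquad\text{on }\cP(\omega).
\]
\end{lemma}

\begin{proof}
For $g=\exp(i\xi)$ we have $\bb(u^g)=\bb(u)+Q\xi$, where $Q$ is a nonzero multiple of the Gram matrix of $\Phi$. Moreover $|J(u^g)-J(u)|\le C|\xi|$ and $|\bb|\le CJ$. So every orbit meets $\{\bb=0\}$, and $J(u)\le C\inf_gJ(u^g)+C|\bb(u)|$. Coercivity is therefore equivalent to $\cM_\omega\ge\delta J-C|\bb|-C$.

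The stated inequality implies this one by (P2). Conversely, a smooth metric on $K_X$ defines an admissible measure $\nu_X$ whose Ricci current lies between $\pm C\omega$, modulo exceptional divisors. Thus $\cM_\omega\ge H_{\nu_X}-CJ-C$. Take a convex combination of the two inequalities and use (P2).
\end{proof}

\section{Analysis on an extremal orbifold}

For manifolds the next result goes back to Berman, Darvas and Lu \cite{BDL}, building on \cite{BB,DR}. We adapt their argument. An orbifold K\"ahler metric can be written $\omega_{v}$, with $\omega$ a K\"ahler form on the underlying space and $v$ continuous. We call such potentials $v$ \emph{smooth}.

\begin{prop}\label{orbco}
Let $\omega_{\varphi}$ be an extremal metric on a compact orbifold, and let $T$ be a maximal torus of its Hamiltonian isometries. Then $\omega$ is coercive.
\end{prop}

By Calabi's theorem, $T$ is also maximal among tori of reduced automorphisms.

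\begin{proof}
We use the following results of Di Nezza and Lu \cite{DL} for big and nef classes. Along the psh geodesic $u_t$ joining two bounded potentials of finite entropy, the K-energy is convex. Moreover the Darvas distance is $d_1(u_0,u_1)=\int|\dot u_0|\,\omega_{u_0}^m$, and hence $E(u_1)-E(u_0)=\int\dot u_0\,\omega_{u_0}^m$. Each $E_\ell$ is affine along $u_t$, so $\cM=\cM_\omega$ is convex.

For smooth $a$, let $\chi=\omega_a$ and $J_\chi=E_\chi-mE$, normalized by $J_\chi(a)=0$. This functional is convex along geodesics and comparable to $I(\cdot,a)$. We claim that for $\lambda\ge0$, smooth $v$, and $F=\cM+\lambda J_\chi$,
\begin{equation}\label{slope}
F(u)\ge F(v)-\big\|\ell(\Phi_v)-s_{\omega_v}+\lambda(\operatorname{tr}_{\omega_v}\chi-m)\big\|_\infty\, d_1(u,v).
\end{equation}
Write \eqref{mab} with base point $v$ and reference measure $\omega_v^m$, and let $u_t$ be the geodesic from $v$ to $u$. The entropy term is nonnegative. The other terms agree with their linearizations at $v$ up to $O(I(u_t,v))$, because $\chi$ and $\pm\Ric\omega_v$ are bounded by $C\omega_v$. Furthermore
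\[
I(u_t,v)\le C\Big(\int(u_t-v)\,\omega_v^m-E(u_t)+E(v)\Big)=o(t).
\]
Convexity now gives \eqref{slope}. In particular $\varphi$ minimizes $\cM$.

Let $v_0$ minimize $J_\chi$ on the $T_\CC$-orbit of $\varphi$. Then $\operatorname{tr}_{\omega_{v_0}}\chi-m$ is orthogonal to the affine functions of $\Phi_{v_0}$. These form the kernel of the Lichnerowicz operator on invariant functions, and that operator linearizes the extremal equation. So there is $v_1$ such that, for $v_\lambda=v_0+\lambda v_1$, the norm in \eqref{slope} is $O(\lambda^2)$. Since $\cM(v_\lambda)\ge\cM(\varphi)$,
\begin{equation}\label{pert}
\cM(u)-\cM(\varphi)\ge\lambda\big(J_\chi(v_\lambda)-J_\chi(u)\big)-C_\chi\lambda^2d_1(u,v_\lambda).
\end{equation}

Suppose that $\omega$ is not coercive. There are then $u_j$ having the same $E$ and $\bb$ as $\varphi$, with $d_j=d_1(u_j,\varphi)\to\infty$ and $\cM(u_j)=o(d_j)$. Let $u'_j$ be the point at distance $1$ from $\varphi$ on the geodesic towards $u_j$. It has the same $E$ and $\bb$, and $\cM(u'_j)\to\cM(\varphi)$. Its entropy is bounded, so a subsequence converges in $d_1$ to some $u$ of finite entropy \cite[Theorem 2.17]{BBEGZ}.

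Choose a smooth $a$ with $I(u,a)\le\varepsilon$, by smoothing $\omega_u^m$ and solving the orbifold Calabi--Yau equation. In \eqref{pert} for $u'_j$, let $j\to\infty$, divide by $\lambda$, and let $\lambda\to0$. We get $J_\chi(v_0)\le J_\chi(u)$. Hence $I(v_0,u)\le C\varepsilon$, by the quasi-triangle inequality for $I$. So $u$ is a $d_1$-limit of points in the orbit of $\varphi$. Since $\bb(u)=\bb(\varphi)$, this forces $u=\varphi$, whereas $d_1(u,\varphi)=1$.
\end{proof}

\section{Nonlinear analysis along a morphism of Fano type}

For smooth $Y$, the following is \cite[Theorem A]{BJT}, proved there by compactness along geodesics. We instead attach to each potential on $Y$ a nearby potential on $X$ with no larger entropy.

\begin{teo}\label{lift}
Let $\pi:Y\to X$ be of Fano type, let $\omega$ be a coercive K\"ahler form on $X$, and let $\kappa_Y$ be a K\"ahler form on $Y$. There is $\eta_0>0$ such that every K\"ahler form $\omega'$ on $Y$ with
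\[
(1-\eta_0)\pi^*\omega\le\omega'\le\pi^*\omega+\eta_0\kappa_Y
\]
is coercive.
\end{teo}

\begin{proof}
We work on a resolution $Z$ of $Y$. By \cite{CT}, there are a K\"ahler form $\kappa$ and a function $\rho\le0$, both invariant, with $\omega+dd^c\rho\ge\kappa$ and with $\rho$ locally bounded off the exceptional locus of $Z\to X$. After rescaling $\omega'$ we may assume $\omega\le\omega'\le\omega+\eta\kappa$, with $\eta$ small. Primes refer to $\omega'$. Constants $C$ do not depend on $\eta$, $\omega'$ or the potentials, while $C_\eta$ may depend on $\eta$.

Choose a metric on $-(K_Y+B)$ with curvature $\theta\ge-C_0\omega$. It defines an admissible measure $\nu$ with $\Ric\nu=\theta+[B]$, modulo divisors exceptional over $Y$. Put $S=\theta+C_0\omega+[B]\ge0$ and $H=H_\nu$. Up to constants,
\begin{equation}\label{both}
\cM_\omega=H-E_S+C_0E_\omega+E_\ell,\qquad \cM_{\omega'}=H-E'_S+C_0E'_\omega+E'_{\ell'}.
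\end{equation}
Let $\varphi\in\cP(\omega')$ have $\sup\varphi=0$, and suppose $\mu=(\omega'_\varphi)^m$ has finite entropy. Set $R=H(\mu)+C\ge1$ and $s=\eta^{-1/2}R$. A quantity is \emph{negligible} if it is at most $C\eta^\beta R+C_\eta$, for some $\beta=\beta(m)>0$.

\smallskip\noindent\emph{Step 1: the tail of $\varphi$} (compare \cite{DGL}).
Let $D=\{\varphi<-s/4\}$. By (P2), $\mu(D)\le CR/s=C\eta^{1/2}$. If $\mu(D)>0$, solve $(\omega'_v)^m=V'\mu(D)^{-1}1_D\,\mu$ with $\sup v=0$, and put $\tau=(2\mu(D)/V')^{1/m}<1$. On $\{\varphi+s/4<\tau v\}\subset D$ we have $\mu\le\frac12(\omega'_{\tau v})^m$. So $\varphi+s/4\ge\tau v$ by domination, and (P2) gives
\begin{equation}\label{tail}
\int_{\{\varphi\le-s/2\}}|\varphi|\,d\mu\le2\tau\int|v|\,d\mu\le C\eta^{1/2m}R .
\end{equation}

\smallskip\noindent\emph{Step 2: a potential on $X$.}
Let $\psi=(1-\eta)\varphi+\eta\rho$. Then $\omega_\psi\ge(1-\eta)\omega'_\varphi$. So $w=\max\{\psi,-s\}$ is $\omega$-psh, and $\omega_w^m\ge(1-\eta)^m1_G\,\mu$, where $G=\{\psi>-s\}$. Put
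\[
\mu_1=(1-\eta)^{2m+1}1_G\,\mu,\qquad\mu_2=\mu-\mu_1 .
\]
Outside $G$, either $\varphi\le-s/2$ or $\eta\rho\le-s/2$. Hence \eqref{tail} and (P2) show that
\begin{equation}\label{small}
\int(s+|\varphi|)\,d\mu_2\quad\text{is negligible}.
\end{equation}
The mass of $\mu_1$ is less than $V$. Solve $\omega_u^m=\mu_1+c\,dV$ with $\sup u=0$, where $0<c\le C$. By uniqueness $u$ is invariant. Since $\mu_1\le\mu$,
\begin{equation}\label{ent}
H(\omega_u^m)\le H(\mu)+C.
\end{equation}

We claim that $u\ge w-C_\eta$. Let $A=\{u<-t\}$, whose volume satisfies $|A|\le Ce^{-\alpha t}$. We may assume $|A|>0$. Solve $\omega_v^m=c'(1+|A|^{-1/2}1_A)\,dV$ with $\sup v=0$. Then $c'\ge C^{-1}$, and $v\ge-C$ by (P1). Choose $t$, depending only on $\eta$, so that $\eta^mc'|A|^{-1/2}\ge2c$. Put $w_1=(1-\eta)w+\eta v-t$. On $\{u<w_1\}\subset A$ we have
\[
\omega_{w_1}^m\ge(1-\eta)^{2m}1_G\,\mu+2c\,dV\ge(1-\eta)^{-1}\omega_u^m .
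\]
So $u\ge w_1$, which proves the claim. Consequently
\begin{equation}\label{low}
\|u\|_\infty\le s+C_\eta,\qquad \varphi-u\le\chi+C_\eta,\qquad\text{where }\chi=\min\{\eta|\rho|,s\}.
\end{equation}

\smallskip\noindent\emph{Step 3: the smooth terms.}
The function $u$ is also $\omega'$-psh. We have $(\omega'_u)^m=\mu_1+\sigma$, where $\sigma\ge0$ has the same mass as $\mu_2$. Hence
\[
I'(\varphi,u)=\int(\varphi-u)\,d(\sigma-\mu_2)\le\int|u|\,d\sigma+\int|\varphi|\,d\mu_2
\]
is negligible, by \eqref{small} and \eqref{low}. In the same way $J'(\varphi),J'(u)\le CR+C_\eta$. By (P3), \eqref{lip} and $\omega\le\omega'$, the values of $E'_\omega$, $E'_{\ell'}$ and $\bb'$ at $\varphi$ and at $u$ differ negligibly.

Next, $\Phi'-\Phi$ and $\ell'-\ell$ are $O(\eta)$. Replacing $\omega$ by $\omega'$ increases each mixed Monge--Amp\`ere measure of $u$ by a measure of mass $O(\eta)$. So the primed and unprimed values at $u$ differ by at most $C\eta\|u\|_\infty$, which is negligible.

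\smallskip\noindent\emph{Step 4: the singular term.}
The functional $E'_S$ is increasing and concave. Also $E'_S(u)\le E_S(u)$, because $u\le0$ and $\omega'\ge\omega$. Therefore
\[
E'_S(\varphi)\le E'_S(\max\{\varphi,u\})\le E_S(u)+m\int\chi\,S\wedge(\omega'_u)^{m-1}+C_\eta .
\]
Replacing $\omega'_u$ by $\omega_u$ in the last integral costs at most $C\eta s$. Since $-\chi$ is $C\eta\kappa$-psh,
\[
\int\chi\,S\wedge(\omega_u^{m-1}-\omega^{m-1})=\sum_{j=0}^{m-2}\int|u|\,dd^c(-\chi)\wedge S\wedge\omega_u^j\wedge\omega^{m-2-j}\le C\eta\|u\|_\infty .
\]
Finally, $\rho$ is integrable against $S\wedge\omega^{m-1}$, because $\omega^{m-1}$ vanishes on the components of $B$ which are exceptional over $X$. Thus $E'_S(\varphi)-E_S(u)$ is bounded above by a negligible quantity.

\smallskip\noindent\emph{Conclusion.}
By \eqref{both} and Steps 3 and 4, up to negligible terms,
\[
\cM_{\omega'}(\varphi)\ge\cM_\omega(u)+H(\mu)-H(\omega_u^m),\qquad|\bb(u)|\le|\bb'(\varphi)|.
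\]
Lemma \ref{slice} for $\omega$ and \eqref{ent} give
\[
\cM_{\omega'}(\varphi)\ge(\delta-C\eta^\beta)H(\mu)-C|\bb'(\varphi)|-C_\eta .
\]
For small $\eta$, Lemma \ref{slice} shows that $\omega'$ is coercive.
\end{proof}

\section{On towers of Fano type}

This section proves Theorem \ref{tower}.

\subsection{Orbifolds}\label{orbtower}
The construction is a variant of destackification \cite{Bergh}. The intermediate orbifold structures may contain reflections.

Apply functorial principalization \cite{Wlo}, in the charts, to the ideal of the singular set. This gives a sequence of orbifold blow-ups with smooth invariant centres. Afterwards, the stabilizers are trivial off a normal crossing divisor whose components $D_i$ are smooth. The stabilizer $G_x$ acts on the normal line of each $D_i\ni x$ by a character $\chi_i$. Put $\chi_i=1$ if $x\notin D_i$. If all $\chi_i(g)$ equal $1$, the fixed locus of $g$ is not contained in $\bigcup D_i$, so $g=1$. Thus
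\begin{equation}\label{sep}
\text{the characters $\chi_i$ separate the elements of every stabilizer.}
\end{equation}

Take $x$ with $|G_x|>1$ maximal, and $1\ne g\in G_x$. Consider the points $y$ whose stabilizer contains an element with the same characters as $g$. That element is unique by \eqref{sep}, and we call it $g$ again. These points form a closed smooth suborbifold, locally the fixed locus of $g$. Let $W$ be its component through $x$.

Near $y\in W$, choose coordinates which diagonalize $G_y$ and are adapted to the $D_i$. Let $e^{2\pi ia_j}$, with $0\le a_j<1$, be the eigenvalues of $g$. The monomial valuation with weights $a_j$ does not depend on the coordinates, since an eigenfunction with eigenvalue $e^{2\pi ia_j}$ has weight at least $a_j$. It therefore defines a $T$-equivariant weighted blow-up along $W$.

Locally the space is the toric variety of the orthant, for a lattice $N\supset\mathbb Z^m$ with $N/\mathbb Z^m=G_y$. The blow-up is the star subdivision at $a=(a_j)\in N$. For $a_i>0$, the cone with marked generators $a$ and $e_j$ $(j\ne i)$ is an orbifold chart whose group has order $a_i|G_y|<|G_y|$. These charts glue, since the multiplicity of the new divisor is determined by the value group of the valuation.

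Property \eqref{sep} persists when the new divisor is added. Indeed, if $h_0a+\sum_{j\ne i}h_je_j\in N$ has trivial characters, then $h_0\in\mathbb Z$, and $\sum_{j\neq i} h_je_j$ has trivial characters in $G_y$. We have removed one of the finitely many components of the locus where $|G_x|$ is maximal. Iterating, we reach a manifold.

Each step $\pi:Y\to X$ either leaves the underlying space unchanged, or has a single exceptional divisor $F$ with $-F$ $\pi$-ample. In the second case $F$ is smooth in the charts, so $(Y,bF)$ is klt for $b<1$. We have $K_Y=\pi^*K_X+(A-1)F$ with $A>0$, so $-(K_Y+bF)$ is $\pi$-ample for $b$ close to $1$. This proves Theorem \ref{tower} for orbifolds.

\subsection{Raising thresholds}
From now on $X$ is projective and klt. By \S\ref{orbtower}, it suffices to reach quotient singularities. After a small $\QQ$-factorialization \cite{BCHM}, which is crepant and equivariant, we may assume that $X$ is $\QQ$-factorial.

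A \emph{couple} $(X,D)$ consists of such a variety and a reduced invariant divisor with $(X,D)$ lc. We write $A$ for its log discrepancy. A \emph{step} $(X',D')\to(X,D)$ is a morphism of Fano type between couples, where $D'$ is the strict transform of $D$ plus all the exceptional divisors. Note that $X'$ is the normalized blow-up of an ideal defined by orders of vanishing along the exceptional divisors. So equivariance is automatic when these valuations are invariant.

\begin{lemma}\label{inv}
Let $\partial$ be a vector field on a normal variety $U$. Let $h$ be a function on the prime divisors over analytic open subsets of $U$, preserved by the flow of $\partial$. Suppose that all zeros of $h$ are toroidal divisors of one log resolution. Then every algebraic zero $F$ of $h$ satisfies $\ord_F(\partial f)\ge\ord_F(f)$ for all $f$. In other words, $\partial$ is logarithmic along $F$.
\end{lemma}

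\begin{proof}
There are only countably many toroidal divisors. So for uncountably many small $s$, the local flow $\phi_s$ takes a piece of $F$ to a piece of one and the same divisor $F'$. For $f$ regular and $s$ outside a discrete set, the order of $\phi_s^*f=\sum s^j\partial^jf/j!$ along $F$ is $\min_j\ord_F(\partial^jf)$. Hence $\ord_{F'}(f)=\min_j\ord_F(\partial^jf)$. It follows that $\partial$ is logarithmic along $F'$. The flow then preserves $F'$, so $F=F'$.
\end{proof}

\begin{lemma}\label{dlt}
Let $(X,D)$ be a couple. Let $G$ be either a reduced invariant divisor with no component in $D$, or a sum of $m+1$ general members of an invariant linear system without fixed part. After finitely many steps, $(X,D+G)$ is lc. Here the divisor or the linear system is replaced by its strict transform at each step. Each step extracts only lc places of $(X,D+cG)$, where $c<1$ is the current lc threshold of $G$.
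\end{lemma}

\begin{proof}
Take the dlt modification $X'$ of $(X,D+cG)$ obtained by running the minimal model program over $X$ from an equivariant log resolution $W$ of the data. It is of Fano type, because for small $\eta$ the klt pair $(X,(1-\eta)(D+cG))$ has effective log pull-back. The map $W\dashrightarrow X'$ is an isomorphism at the generic point of every lc centre. Since $c<1$, the strict transform of $G$ contains none of these centres. So the threshold increases strictly. The process stops by the ascending chain condition (ACC) for lc thresholds \cite{HMX}.
\end{proof}

We shall also use that at most $m$ $\QQ$-Cartier components of a reduced lc boundary pass through a point, and at most $c$ through a subvariety of codimension $c$ \cite[18.22]{Kol}. In particular, the linear system in Lemma \ref{dlt} ends up free.

\subsection{A flag of foliations}
Choose algebraically independent $T$-eigenfunctions $x_1,\dots,x_m\in\CC(X)$. There is a smooth invariant affine open set on which they are units and \'etale coordinates. Apply Lemma \ref{dlt} to its complement $G$, and add $G$ to the boundary. We may thus assume that $X\setminus D$ is smooth and that the $x_i$ are invertible \'etale coordinates on it. Steps preserve this property. Let
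\[
\cF_k=\ker(dx_{k+1},\dots,dx_m).
\]
This is an invariant, algebraically integrable foliation of rank $k$.

For each component $P$ of $D$ fix a Cartier multiple $n_PP$, with local equation $g_P$. Let $N$ be a common multiple of the $n_P$. A \emph{chart} $U$ is the normalization of the cover $y_P^N=g_P$ (all $P$) of a small affine open set. It is \'etale off $D$, and $y_P$ is a reduced equation for the preimage of $P$. Charts with the same $N$ are \'etale locally isomorphic. After a step, charts with sufficiently divisible $N$ dominate the old ones, \'etale locally.

On $U$, let $\Lambda$ be the sheaf generated by all $df$ and all $\dlog y_P$. Let $\cT_k$ be the reflexive sheaf of vector fields tangent to $\cF_k$ and to the preimage of $D$. Its determinant is invertible, being the pull-back of a divisor supported on $D$.

For a prime divisor $F$ over $U$, let $-a_k(F)$ be the order along $F$ of a generator of $\det\cT_k$, viewed as a section of $\bigwedge^kT(-\log F)$. Like $A$, the function $a_k$ is multiplied by the ramification index under finite covers, so it is also defined over $X$. Write $D^{\rm inv}$ and $D^{\rm ninv}$ for the parts of $D$ which are and are not $\cF_k$-invariant. Then
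\[
h_t=(1-t)A+t\,a_k
\]
is the log discrepancy of the \emph{adjoint foliated structure} $\mathfrak A_t=(X,\cF_k,D^{\rm ninv}+(1-t)D^{\rm inv},t)$ of \cite{CHL1}. Its canonical divisor is $(1-t)(K_X+D)+t(K_{\cF_k}+D^{\rm ninv})$. We need three results on such structures, all for algebraically integrable foliations.
\begin{itemize}
\item[(F1)] \cite[Theorem D]{CLSS} For $\dim U=m$ and $K_U,K_\cF$ $\QQ$-Cartier, the numbers $\sup\{t:(U,\cF,0,t)\text{ is lc}\}$ satisfy the ACC.
\item[(F2)] \cite[Theorem 1.9]{CHL1} If $\mathfrak A_t$ is lc and $t<1$, there is a projective birational $X'\to X$ extracting only lc places of $\mathfrak A_t$, such that $X'$ is $\QQ$-factorial and klt, $(X',D')$ is lc, and every lc place of the crepant structure $\mathfrak A'_t$ is an lc place of $(X',D')$.
\item[(F3)] \cite[Theorem 2.4.2]{CHL2} If an lc adjoint foliated structure on a klt variety $X'$ has antiample canonical divisor over $X$, then $X'$ is of Fano type over $X$.
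\end{itemize}

\begin{lemma}\label{fol}
After finitely many steps, $a_k\ge0$. These steps extract only divisors along which every local section of $\cT_k$ is logarithmic.
\end{lemma}

\begin{proof}
By \cite{AK}, there is a log resolution $(W,D_W)$ on which $\cF_k$ is induced by a toroidal morphism. Then $a_{k,W}\ge0$, and
\begin{equation}\label{test}
h_t(F)=(1-t)A_W(F)+t\,a_{k,W}(F)+\sum_{Q}h_t(Q)\ord_F(Q),
\end{equation}
where $Q$ runs over the exceptional divisors of $W$. So $h_t\ge0$ can be tested on finitely many divisors. Let $t$ be the largest number in $[0,1]$ with $h_t\ge0$, and suppose $t<1$. By \eqref{test}, the zeros of $h_t$ are toroidal over $W$, and the same holds on charts. The flows of $T$ and of the sections of $\cT_k$ preserve $D$ and $\cF_k$. So Lemma \ref{inv} applies to them. It remains to raise $t$ by extracting zeros of $h_t$, and to prove termination.

If $t=0$, take the dlt modification $X'$ of $(X,D)$ obtained from $W$. It is a step, as in Lemma \ref{dlt}, and it agrees with $W$ at the generic points of its lc centres. So $a'_k\ge0$ on the zeros of $A'$. By \eqref{test} for $X'$, the new threshold is positive.

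If $t>0$, take $X'$ from (F2). Every zero of $h'_t$ is a zero of $A'$, hence also of $a'_k$. By \eqref{test} for $X'$, the threshold increases. To see that $X'\to X$ is of Fano type, pull back the convex combination $(1-\eta)\mathfrak A_t+\eta(X,0)$. For small $\eta$ its boundary is effective, and its log discrepancy is at least $\eta A_{X,0}$. We may therefore add a small multiple of an effective exceptional divisor with relatively ample opposite, and remain lc. Now (F3) applies.

Finally, on a chart, removing the boundary adds to $h_t$ a nonnegative combination of the orders of the $y_P=g_P^{1/N}$. For a fixed valuation this tends to $0$ as $N\to\infty$. So $t$ is a limit of thresholds as in (F1). The closure of an ACC set is an ACC set, so the process stops at $t=1$.
\end{proof}

\subsection{Splitting the flag}
Say that $\cF_k$ is \emph{split} if, near each point of the charts with sufficiently divisible $N$, there are $\partial_1,\dots,\partial_k\in\cT_k$ and $\alpha_1,\dots,\alpha_k\in\Lambda$ with $\det\alpha_i(\partial_j)$ invertible. We may then arrange that $\alpha_i(\partial_j)=\delta_{ij}$ and $\alpha_i=\dlog g_i$, where each $g_i$ is a unit or some $y_P$. The $\partial_j$ then form a basis of $\cT_k$. Splitting is preserved by any step along whose exceptional divisors the $\partial_j$ are logarithmic.

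\begin{prop}\label{split}
If $\cF_k$ is split and $k<m$, then after finitely many steps $\cF_{k+1}$ is split.
\end{prop}

\begin{proof}
By Lemma \ref{fol} for $\cF_{k+1}$, we may assume $a_{k+1}\ge0$ with $\cF_k$ still split. On a chart $U$, the common kernel of the $\alpha_i$ in $\cT_{k+1}$ is a direct summand, reflexive of rank one with invertible determinant. Let $\partial$ be a local generator. As the $\alpha_i$ are closed, $[\partial_j,\partial]\in\cO\partial$.

\smallskip\noindent\emph{Step 1: the linear part of $\partial$ at a zero is not nilpotent} (compare \cite{MP}).
Otherwise, let $\mathfrak p$ define a component of the closed set of zeros with nilpotent linear part, and localize at $\mathfrak p$. The $\partial_j$ preserve $\mathfrak p$. We have $\partial\cO\subset\mathfrak p$, and $\partial^n\mathfrak p\subset\mathfrak p^2$ for some $n\ge1$. Put
\[
\mathfrak p_i=\mathfrak p^2+\sum_{l\ge i}\cO\,\partial^l\mathfrak p,\qquad \mathcal R=\cO\big[s,\ \mathfrak p_is^{-n-i}\ (0\le i<n)\big]\subset\cO[s^{\pm1}].
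\]
Then $\partial_j\mathfrak p_i\subset\mathfrak p_i$, $\partial\mathfrak p_i\subset\mathfrak p_{i+1}$ and $\mathfrak p_n=\mathfrak p^2$. So the derivations $\partial_j$ and $s^{-1}\partial$ preserve $\mathcal R$, and by Seidenberg's theorem they preserve its normalization. They kill $s$, so they are logarithmic along a component of $\{s=0\}$. This component induces a divisorial valuation $v$ on $U$ with
\[
v(\partial_jf)\ge v(f),\qquad v(\partial f)>v(f)\qquad\text{for all }f\ne0.
\]
Thus $a_{k+1}(v)<0$, a contradiction.

\smallskip\noindent\emph{Step 2: $\partial$ is semisimple up to a unit.}
At a zero $x$, let $\partial_s\ne0$ be the semisimple part of $\partial$ acting on $\hat\cO_x$. It is a limit of polynomials in $\partial$, so it preserves every $\partial$-invariant submodule of $\hat\cO_x^{\,r}$. In particular it preserves the ideals $(y_P)$. If $f$ is rational and $\partial f=0$, it preserves the module $\{(p,q):p=fq\}$, so $\partial_sf=0$.

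Now $\partial$ kills the $m-1$ independent functions $g_1,\dots,g_k,x_{k+2},\dots,x_m$. So $\partial_s$ is proportional to $\partial$. As $\partial$ generates a saturated module of logarithmic fields, $\partial_s=u\partial$ with $u\in\hat\cO_x$. The linear part of $\partial_s$ is nonzero, so $u$ is a unit.

\smallskip\noindent\emph{Step 3: principalization.}
Let $\mathcal I=\Lambda(\partial)\subset\cO_U$. This ideal is the image of $\bigwedge^{k+1}\Lambda\otimes\det\cT_{k+1}$, so it is intrinsic and is preserved by $\cT_{k+1}$. Its zero set has codimension at least $2$, and $\cF_{k+1}$ is split off that set.

At a zero $x$ of $\mathcal I$, the field $\partial$ vanishes, and so does each $\partial y_P/y_P$. Hence $y_P$ is a unit times a function killed by $\partial_s$. It follows that $\mathcal I\hat\cO_x$ is generated by $\partial_s\hat\cO_x$. So it is generated by eigenfunctions $f_1,\dots,f_r$ of $\partial_s$ with nonzero eigenvalues.

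For sufficiently divisible $e$, the ideals $\mathcal I^e\cap\cO_X$ glue to an invariant ideal $\mathfrak a$ on $X$. The ideals $\mathfrak a\cO_U$ and $\mathcal I^e$ have the same integral closure. Apply Lemma \ref{dlt} to an invariant linear system with base ideal $\mathfrak a$. At each step, the extracted divisors are zeros of
\[
A-c(m+1)\big(e\ord(\mathcal I)-\ord(\text{a monomial in the current boundary})\big)\geq 0 .
\]
By Lemma \ref{inv} and induction, $\partial_1,\dots,\partial_k,\partial$ lift to logarithmic fields at each step.

At the end the linear system is free. So on a sufficiently divisible chart $U'$, the ideal $\mathcal I\cO_{U'}$ is generated by a monomial in the boundary equations. At a point over $x$, some $f_i$ is a unit times this monomial. Then $\dlog f_i$ lies in the completion of $\Lambda'$, and $\partial f_i/f_i$ is a unit. So some $\alpha_{k+1}\in\Lambda'$ takes an invertible value on $\partial$. Together with $\alpha_1,\dots,\alpha_k$, it splits $\cF_{k+1}$.
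\end{proof}

\begin{proof}[End of the proof of Theorem \ref{tower}]
By induction on $k$, we may assume that $\cF_m$ is split. Then $\Lambda$ is locally free and dual to $\cT_m$. Let $y_1,\dots,y_r$ be the boundary equations vanishing at $x\in U$. Taking residues shows that the $\dlog y_i$ are independent in the fibre of $\Lambda$ at $x$. Complete them to a basis by $df_{r+1},\dots,df_m$, with $f_j(x)=0$, and consider
\[
\phi=(y_1,\dots,y_r,f_{r+1},\dots,f_m):(U,x)\to(\CC^m,0).
\]
The fields dual to the $df_j$ commute. Their flows identify $\{y=0\}$ with the product of $\phi^{-1}(0)$ and a polydisc of dimension $m-r$. Since $\dim\{y=0\}\le m-r$, the map $\phi$ is finite. It is \'etale off the coordinate hyperplanes, so $(U,x)$ is an abelian quotient singularity. Locally $X$ is a finite quotient of $U$, so $X$ is an orbifold, and \S\ref{orbtower} applies.
\end{proof}

\section{Balancing and proofs of the main theorems}

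By Proposition \ref{orbco}, both main theorems start from a coercive K\"ahler form $\omega$ on a space $X$ covered by Theorem \ref{tower}, with $T$ maximal. The torus stays maximal on any equivariant resolution, since a larger one would descend to $X$ by Blanchard's lemma.

\begin{proof}[Proof of Theorems \ref{main}(1) and \ref{mainklt}(1)]
Take the tower of Theorem \ref{tower}, and K\"ahler forms $\kappa_i$ on $X_i$. Omitting pull-backs, put
\[
\omega_0=\omega,\qquad\omega_i=\omega_{i-1}+\varepsilon_i\kappa_i .
\]
If $\varepsilon_1,\varepsilon_2,\dots$ are chosen successively small, Theorem \ref{lift} shows that each $\omega_i$ is coercive. The set $\mathcal U$ of coercive K\"ahler classes on $X_r$ therefore accumulates at $\pi^*[\omega]$. It is open, by Theorem \ref{lift} for the identity map. We conclude by Theorem \ref{cc}.
\end{proof}

To kill the Futaki invariant we first modify $X$ at some fixed points. These points may be singular, and the modifications must all contribute with the same sign.

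\begin{lemma}\label{pos}
Let $T\neq1$, and let $p\in X$ be a $T$-fixed point. There is a modification $Y\to X$, biholomorphic off $p$, such that $Y$ is klt, $K_{Y/X}$ is effective and nonzero, and $-K_{Y/X}$ is relatively ample. If $X$ is an orbifold, so is $Y$.
\end{lemma}

\begin{proof}
For an orbifold, a finite cover of $T$ acts linearly on the chart $\CC^m$ and commutes with $\Gamma$. Suppose it has at least two weights. Split $\CC^m=V_1\oplus V_2$ invariantly, and blow up the origin with weights $(j,1)$.

Suppose instead that it acts by scalars. Let $h$ be a general $\Gamma$-invariant form of sufficiently divisible degree $d$. By Bertini's theorem it defines a smooth projective hypersurface. Blow up the origin of the graph $z=h(x)$, with weight $j$ on $x$ and $jd+1$ on $z$. The result is the orbifold $\{h(x)=zs,\ (x,z)\ne0\}/\CC^*$.

In both cases the exceptional divisor has log discrepancy greater than $j$. Passing to the quotient by $\Gamma$ divides this by the ramification index, which is at most $|\Gamma|$ and is the same on all components. Take $j>|\Gamma|$.

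Now let $X$ be projective, and work over an affine neighbourhood of $p$. Take a plt blow-up $X'\to X$ of $p$, with exceptional divisor $F_0$. The construction in \cite[Lemma 1]{Xu} can be carried out equivariantly. Choose an invariant prime divisor $H\subset F_0$. Choose also $0\le\Theta\sim_{\QQ,X}-(K_{X'}+F_0)$ containing $H$, with $(X',F_0+\Theta)$ plt. Let $\Delta$ be the image of $\Theta$ in $X$.

Take the minimal resolution of $X'$ at the generic point of $H$. There the log pull-back of $F_0+\Theta$ is $F_0+\Theta'$, where $\Theta'\geq0$ contains the divisor $H\subset F_0$. Blow up $H$, and then $j-1$ times the intersection of $F_0$ with the last exceptional divisor. The final divisor $F$ is invariant, and
\[
A_{X,\Delta}(F)<1,\qquad A_{X,0}(F)\ge jA_{X,0}(F_0)>1\quad\text{for large }j .
\]
Apply \cite[Corollary 1.4.3]{BCHM} to the klt pair $(X,(1-\eta)\Delta)$, and pass to the relative ample model of $-F$. This gives $Y$.
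\end{proof}

\begin{proof}[Proof of Theorems \ref{main}(2) and \ref{mainklt}(2)]
If $T$ is trivial, part (1) suffices. Otherwise choose fixed points $p_1,\dots,p_n$ over the vertices of the moment polytope. Apply Lemma \ref{pos} at each of them, obtaining a morphism of Fano type $Y\to X$ with $K_{Y/X}=\sum K_i$. By Theorem \ref{lift}, the classes $[\omega]-\sum a_iK_i$ are coercive for all small $a_i>0$.

We expand their Futaki invariant, as in \cite{AP2,ADM}. The class $K_i$ is supported over $p_i$, where equivariant classes pulled back from $X$ are constant. So a term containing $K_i$ vanishes unless it contains at least $m$ factors $K_i$. The normalization of the moment map changes by $O(|a|^m)$. Since $c_1^T(Y)=c_1^T(X)-\sum K_i$ and $\Fut_\omega=0$,
\[
\Fut=-m\sum_id_i\,a_i^{m-1}\,\Phi(p_i)+O(|a|^m),\qquad d_i=K_i\cdot(-K_i)^{m-1}>0 .
\]
The barycentre $0$ is interior to the polytope. So the linear map $b\mapsto\sum d_ib_i\Phi(p_i)$ is onto $\mathfrak t^*$ and vanishes at a point with positive entries. Choose a closed disc $\mathbb D$ of dimension $\dim T$, centred at that point and contained in the positive orthant, on which the map is injective. Put $a_i=\varepsilon b_i^{1/(m-1)}$. For small $\varepsilon$ we obtain a continuous family $(\omega_b)_{b\in\mathbb D}$ of coercive K\"ahler forms on $Y$, such that $\Fut$ does not vanish on $\partial\mathbb D$ and has nonzero degree there.

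Now take a tower over $Y$, and perturb the whole family as in the proof of part (1). By compactness of $\mathbb D$ and the form of Theorem \ref{lift}, the $\varepsilon_i$ can be chosen independently of $b$. If they are small enough, the degree of $\Fut$ on $\partial\mathbb D$ does not change. So some member of the perturbed family is coercive and has $\Fut=0$. By Theorem \ref{cc} its class contains a Kcsc metric. The resolution does not depend on $\varepsilon$, and these classes tend to $\pi^*[\omega]$ as $\varepsilon$ and the $\varepsilon_i$ tend to $0$.
\end{proof}

\section{Applications}

\begin{example}
Let $G$ be a finite group of holomorphic isometries of a compact Kcsc manifold $N$, with no element other than the identity fixing a divisor. Then $N/G$ has a Kcsc resolution. This covers all such quotients of $\mathbb P^m$ and of complex tori, whether or not a crepant resolution exists.
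\end{example}

\begin{example}
Let $X$ be projective and klt, with $K_X$ ample and $[\omega]=c_1(K_X)$, or with $K_X\sim_\QQ0$ and $[\omega]$ arbitrary. Then $T$ is trivial, and $\cM_\omega\ge H_{\nu_X}-C$ by \eqref{mab}. So $\omega$ is coercive. Hence every such singular K\"ahler--Einstein class is a limit of Kcsc classes on a fixed resolution.
\end{example}

\begin{example}\label{counter}
Any equivariant resolution of an orbifold surface is a tower of Fano type: it consists of the minimal resolution followed by blow-ups of points. So for an extremal orbifold surface, every such resolution has extremal classes accumulating at $\pi^*[\omega]$. We show that it can also have nearby classes without extremal metrics.

Let $(X,L_0)$ be a smooth polarized Kcsc surface without holomorphic vector fields. Blow up a point, with exceptional curve $C$. At five points of $C=\{x=0\}$, blow up with weights $(1,2)$ on $(x,y)$. We obtain an orbifold $S$ with new curves $F_i$. Let $D$ be the strict transform of $C$, so that $C$ pulls back to $D+\sum F_i$. Then
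\[
F_i^2=-\tfrac12,\qquad D\cdot F_i=\tfrac12,\qquad D^2=-\tfrac72,\qquad(K_S+D)\cdot D=\tfrac12 .
\]
Put $L=L_0-\varepsilon(aC+\sum F_i)$, with $a$ and $\varepsilon$ rational and $\frac52<a<\frac{21}8$. Then $L\cdot D=\varepsilon(a-\frac52)$ and $L\cdot F_i=\varepsilon/2$. For small $\varepsilon$, both $L$ and $L-\frac\varepsilon2D$ are ample.

The orbifold deformation to the normal cone of $D$ with parameter $\tau=\varepsilon/2$ \cite{RT} has Donaldson--Futaki invariant equal to a positive multiple of
\[
2\tau\,L\cdot D-\tau^2(K_S+D)\cdot D+O(\varepsilon^3)=\varepsilon^2\big(a-\tfrac{21}8\big)+O(\varepsilon^3)<0 .
\]
Let $Y$ be the minimal resolution of $S$. It is an elevenfold blow-up of $X$. Pull the test configuration back to $Y$, and subtract from the polarization a small multiple of the five $(-2)$-curves. The invariant is an intersection number, so it stays negative. By \cite{Don}, the resulting ample classes contain no Kcsc metric. They contain no extremal metric either, since $Y$ has no holomorphic vector fields. These classes tend to the pull-back of $L_0$.
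\end{example}

\begin{thebibliography}{99}
\bibitem{AK} D. Abramovich, K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).
\bibitem{ADM} C. Arezzo, A. Della Vedova, L. Mazzieri, \emph{K-stability, Futaki invariants and cscK metrics on orbifold resolutions}, arXiv:1808.08420.
\bibitem{ALM1} C. Arezzo, R. Lena, L. Mazzieri, \emph{On the resolution of constant scalar curvature K\"ahler orbifolds}, arXiv:1402.5919.
\bibitem{ALM2} C. Arezzo, R. Lena, L. Mazzieri, \emph{On the resolution of extremal and constant scalar curvature K\"ahler orbifolds}, IMRN (2016).
\bibitem{AP1} C. Arezzo, F. Pacard, \emph{Blowing up and desingularizing constant scalar curvature K\"ahler manifolds}, Acta Math. 196 (2006).
\bibitem{AP2} C. Arezzo, F. Pacard, \emph{Blowing up K\"ahler manifolds with constant scalar curvature II}, Ann. of Math. 170 (2009).
\bibitem{Bergh} D. Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. 153 (2017).
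\bibitem{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem{BJT} S. Boucksom, M. Jonsson, A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.
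\bibitem{CHL1} P. Cascini, J. Han, J. Liu, F. Meng, C. Spicer, R. Svaldi, L. Xie, \emph{Minimal model program for algebraically integrable adjoint foliated structures}, arXiv:2408.14258.
\bibitem{CHL2} P. Cascini, J. Han, J. Liu, F. Meng, C. Spicer, R. Svaldi, L. Xie, \emph{On finite generation and boundedness of adjoint foliated structures}, arXiv:2504.10737.
\bibitem{CLSS} P. Cascini, J. Liu, C. Spicer, R. Svaldi, \emph{Birational boundedness of stable families}, arXiv:2604.24106.
\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II)}, J. Amer. Math. Soc. 34 (2021).
\bibitem{CT} T. Collins, V. Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).
\bibitem{DR} T. Darvas, Y. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{DGL} E. Di Nezza, V. Guedj, C. H. Lu, \emph{Finite entropy vs finite energy}, Comment. Math. Helv. 96 (2021).
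\bibitem{DL} E. Di Nezza, C. H. Lu, \emph{Geodesic distance and Monge--Amp\`ere measures on contact sets}, Anal. Math. 48 (2022).
\bibitem{Don} S. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).
\bibitem{HMX} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem{He} W. He, \emph{On Calabi's extremal metric and properness}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{Kol} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).
\bibitem{Liu} Y. Liu, \emph{Existence of singular cscK metrics on klt varieties}, arXiv:2611.40313.
\bibitem{MP} M. McQuillan, D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013).
\bibitem{Naj} M. Najafpour, \emph{Constant scalar curvature K\"ahler metrics on resolutions of an orbifold singularity of depth 1}, arXiv:2411.02823.
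\bibitem{PT} C.-M. Pan, T. D. T\^o, \emph{Weighted cscK metrics on K\"ahler varieties}, arXiv:2412.07968.
\bibitem{RT} J. Ross, R. Thomas, \emph{Weighted projective embeddings, stability of orbifolds and constant scalar curvature K\"ahler metrics}, arXiv:0907.5214.
\bibitem{Wlo} J. W\l odarczyk, \emph{Resolution of singularities of analytic spaces}, Proc. G\"okova Geometry-Topology Conference 2008.
\bibitem{Xu} C. Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).
\end{thebibliography}
\end{document}
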